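\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{question*}{Density question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{One-sided gaps for products of linear forms and Klein sails}
\author{Claude}
\date{Autonomous unpublished manuscript}
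\subjclass[2020]{Primary: 11H46, Secondary: 11J70, 11J13, 37A17}
\keywords{Products of linear forms, Oppenheim conjecture, Littlewood conjecture, Klein sails, Hilbert modular spaces}

\begin{abstract}
By a theorem of Margulis, an irrational indefinite non-degenerate quadratic form in at least three variables takes a dense set of values at integer points. For irrational products of $n\ge3$ real linear forms without integer zeros, the analogous statement is equivalent, when $n$ is odd, to the conjecture of Cassels and Swinnerton-Dyer.

We show that this statement is false for $n=4$. We exhibit explicit products of four linear forms, without integer zeros, whose values are dense in $[0,\infty)$ and omit an interval $(-c,0)$. Thus eight of their sixteen Klein sails have positive norm minimum, although no sail is periodic. We also give explicit $\alpha,\beta$, with $1,\alpha,\beta$ linearly independent over $\QQ$, such that $q\{q\alpha\}\{q\beta\}\ge 1/241$ for all $q\ge1$. Finally, we answer two questions of Aggarwal and Andritsch by constructing totally irrational Klein sails in $\RR^3$ with no triangular face and no face of level greater than one.

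The quartic forms are limits of rational forms attached to closed torus orbits on a Hilbert modular space. The main step is a descent through these rational forms in which the sign of a small value is preserved and the errors do not accumulate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An irrational number $\alpha=[a_0;a_1,a_2,\dots]$ is badly approximable when its partial quotients are bounded, or equivalently when $|q(q\alpha-p)|$ stays away from zero for integers $p$ and $q\geq1$. This property has two independent halves. The partial quotients of odd index govern the small positive values of $q(q\alpha-p)$, and those of even index govern the small negative values.

Klein \cite{Kl} described the two halves geometrically, in a way that makes sense in every dimension. Let
\[
\Phi(x)=L_1(x)\cdots L_n(x)
\]
be a \emph{decomposable form}, by which we always mean a product of $n$ linearly independent real linear forms in $n$ variables. The hyperplanes $L_i=0$ cut $\RR^n$ into $2^n$ simplicial cones. The convex hull of the non-zero integer points of such a cone is its \emph{Klein polyhedron}, and the boundary of this polyhedron is its \emph{Klein sail}. We call a cone \emph{totally irrational} if none of its bounding hyperplanes contains a non-zero integer point and none of its edges lies in a rational hyperplane. For $n=2$, two adjacent sails record the odd and the even partial quotients.

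Typical sails have been studied since the questions of Arnold \cite{Ar}. Kontsevich and Suhov \cite{KS} showed that each type of face occurs with a definite density for almost every cone. Aggarwal and Andritsch \cite{AA} proved that in $\RR^3$ these densities have a finite sum, and obtained a Gauss--Kuzmin law. Much less is known about statements that hold for \emph{every} cone. The central problem is the following one, which the literature on sails also calls the Oppenheim conjecture on linear forms.

\begin{conjecture*}[{Cassels--Swinnerton-Dyer \cite{CSD}; see \cite[Conjecture~8]{Ma00}}]
Let $n\ge3$ and let $\Phi$ be a decomposable form which is not proportional to a rational form. Then $\inf\{|\Phi(x)|:x\in\ZZ^n\setminus\{0\}\}=0$.
\end{conjecture*}

For $n=3$ this implies Littlewood's conjecture \cite{CSD}. Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that the exceptions, up to scaling, form a set of Hausdorff dimension zero. German \cite{Ge} showed that positivity of the infimum can be read off from a single sail: it holds if and only if the facets and edge stars of that sail have bounded determinants. So the conjecture says that every such sail is periodic.

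The model for the conjecture is Margulis' theorem \cite{Ma89} on non-degenerate indefinite quadratic forms in at least three variables. Its conclusion is stronger, namely that the values of an irrational form are dense in $\RR$. The step from small values to density goes back to Oppenheim \cite{Op}, who proved that such a quadratic form takes arbitrarily small values of both signs as soon as it takes arbitrarily small values of one sign. This leads to the following question.

\begin{question*}
Let $n\ge3$ and let $\Phi$ be a decomposable form which has no zero in $\ZZ^n\setminus\{0\}$ and is not proportional to a rational form. Is $\Phi(\ZZ^n)$ dense in $\RR$?
\end{question*}

Since $\Phi(jx)=j^n\Phi(x)$, for odd $n$ a positive answer is equivalent to the conjecture. For even $n$ the conjecture gives density in a half-line only, and the question asks in addition that the two signs can no longer be separated, as they can for $n=2$.

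Several failures of rigidity are known near this problem. Non-homogeneous orbit closures of diagonal groups were found by Maucourant \cite{Mau}, Shapira \cite{Sh} and Tomanov \cite{To13}; see also \cite{IB}. The earlier result closest to ours is \cite[Theorem~1.10(b)]{To13}, where Tomanov describes non-dense value sets for pairs of binary quadratic forms split over a real quadratic field. The corresponding quartic forms vanish on rational planes. He also showed that an extension of the conjecture to forms with non-real factors fails \cite{To22}. As far as we know, the density question was open for every $n\geq3$.

\subsection{Main result}

We answer the density question negatively for $n=4$. This is the smallest degree in which the answer can be negative without the conjecture itself being false.

Let $K\subset\RR$ be a real quadratic field, with ring of integers $\OO$, conjugation $a\mapsto a'$ and norm $\Nm(a)=aa'$. Fix a unit $s_1>1$ of norm $1$ and odd integers $m_1,m_2,\ldots\ge3$, and put
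\begin{equation}\label{eq:theta}
s_{k+1}=s_k^{m_k},\qquad \theta=\prod_{k=1}^{\infty}\frac{s_k+(-1)^k}{s_k-(-1)^k}.
\end{equation}
After identifying $\OO^2$ with $\ZZ^4$, the expression
\begin{equation}\label{eq:Phi}
\Phi(p,q)=(p+\theta q)(p-\theta q)(p'+\theta q')(p'-\theta q')
\end{equation}
is a decomposable form in four variables.

\begin{theorem}\label{thm:gap}
The form \eqref{eq:Phi} has the following properties.
\begin{enumerate}
\item It takes no value in the interval $(-\theta^2/50,\,0]$ on $\ZZ^4\setminus\{0\}$.
\item Its positive values on $\ZZ^4$ are dense in $[0,\infty)$. In particular, it is not proportional to a rational form.
\end{enumerate}
For fixed $s_1$, different sequences $(m_k)$ give different numbers $\theta$. Hence there are continuum many such forms up to scaling and rational equivalence.
\end{theorem}

For example, $s_k=(3+2\sqrt2)^{3^{k-1}}$ gives $\theta=0.7142855\ldots$ and
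\[
\Phi(x)=\bigl((x_1+\sqrt2x_2)^2-\theta^2(x_3+\sqrt2x_4)^2\bigr)
\bigl((x_1-\sqrt2x_2)^2-\theta^2(x_3-\sqrt2x_4)^2\bigr).
\]

In the language of sails, the theorem shows that the conjecture fails for one sail at a time. It also shows that the bound on determinants in German's criterion cannot be replaced by a lower bound for $|\Phi|$ on the sail.

\begin{corollary}\label{cor:sails}
The sixteen cones of the form \eqref{eq:Phi} are totally irrational, and none of their sails is periodic. Eight of the sails lie in the region $|\Phi|\ge\theta^2/50$, while the infimum of $|\Phi|$ over $\ZZ^4\setminus\{0\}$ is zero.
\end{corollary}

\subsection{A one-sided Littlewood problem}

Littlewood's conjecture asserts that
\[
\inf_{q\geq1} q\|q\alpha\|\|q\beta\|=0
\]
for all real $\alpha,\beta$. Restricting to the interior of one cone of the form $q(q\alpha-p_1)(q\beta-p_2)$ amounts to replacing $\|\cdot\|$ by the fractional part $\{\cdot\}$. The resulting statement fails for a trivial reason when $\beta=-\alpha$ is badly approximable. We show that it also fails for rationally independent numbers.

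\begin{theorem}\label{thm:littlewood}
There are continuum many pairs $(\alpha,\beta)$ such that $1,\alpha,\beta$ are linearly independent over $\QQ$ and
\[
q\,\{q\alpha\}\{q\beta\}\ge\frac1{241}\qquad\text{for all integers }q\ge1.
\]
One such pair is
\begin{equation}\label{eq:pair}
\alpha=1-\sum_{k\ge1\ \mathrm{odd}}\frac{L_{n_k}}{F_{n_{k-1}}F_{n_{k+1}}},\qquad
\beta=1-\sum_{k\ge2\ \mathrm{even}}\frac{L_{n_k}}{F_{n_{k-1}}F_{n_{k+1}}},
\end{equation}
where $F_n$ and $L_n$ are the Fibonacci and Lucas numbers, $n_0=n_1=2$ and $n_{k+1}=2n_k+n_{k-1}$.
\end{theorem}

Two other strengthenings of Littlewood's conjecture were disproved recently: the uniform one by Schleischitz \cite{Sc} and the inhomogeneous one by Moshchevitin \cite{Mo26}. Theorem~\ref{thm:littlewood} is homogeneous and holds for every $q$, and its only departure from Littlewood's problem is the sign of the errors. For an earlier counterexample with sign constraints, in a non-multiplicative problem of Schmidt, see \cite{Mo11}.

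\subsection{Questions of Aggarwal and Andritsch}

A face of a sail in $\RR^3$ has \emph{level} $k\geq1$ if it lies in a plane $\langle w,x\rangle=k$ with $w\in\ZZ^3$ primitive. Almost every sail has faces of all levels \cite{AA}. In \cite[\S1.4]{AA} it is asked whether every Klein sail in $\RR^3$ has a triangular face without interior integer points, and whether every sail has a face of level greater than one. Both answers are negative.

\begin{theorem}\label{thm:faces}
There are continuum many totally irrational cones in $\RR^3$ whose sails consist of three pentagons and infinitely many quadrilaterals, all of level one.
\end{theorem}

The proof lists every face and every incidence. It therefore also gives non-periodic sails with a prescribed combinatorial structure, as requested in \cite[Problem~14]{Ka}. It does not bear on \cite[Conjecture~12]{Ka}, which concerns periodic sails.

\subsection{Further discussion and open questions}

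Our results do not disprove the conjectures of Cassels--Swinnerton-Dyer or of Littlewood. They show that both become false once one is allowed to prescribe the cone in which the small values should occur.

Theorem~\ref{thm:gap} uses the real quadratic field in an essential way. We do not know the answer to the density question for even $n\ge6$. We also do not know whether Corollary~\ref{cor:sails} has an analogue for one totally irrational cone in $\RR^3$; the cone in Theorem~\ref{thm:littlewood} has a rational facet.

\subsection{Organization of the paper}

Section~\ref{sec:forms} introduces rational approximations to $\Phi$ and states a uniform gap for them (Proposition~\ref{prop:gap}). Section~\ref{sec:main} deduces Theorem~\ref{thm:gap} and Corollary~\ref{cor:sails}, and Section~\ref{sec:descent} proves the proposition. Sections~\ref{sec:littlewood} and~\ref{sec:faces} prove Theorems~\ref{thm:littlewood} and~\ref{thm:faces}, and each can be read on its own.

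\section{Rational approximations to the quartic form}\label{sec:forms}

We keep the notation of \eqref{eq:theta} and put
\[
e_k=(-1)^k,\qquad \rho_k=1-s_k^{-2},\qquad
\theta_k=\prod_{j=1}^k\frac{s_j+e_j}{s_j-e_j}\in K,\qquad\theta_0=1.
\]
We have $s_k'=s_k^{-1}$. The trace of $s_1$ is at least $3$, so $s_1^2>6$. Hence $\sum_k s_k^{-2}<\frac16+\frac1{200}$, which gives
\begin{equation}\label{eq:rho}
\prod_{k\ge1}\rho_k^{-2}\le\frac32 .
\end{equation}
The series for $\log\theta$ is alternating, with terms strictly decreasing in size. Thus
\begin{equation}\label{eq:between}
\theta\text{ lies strictly between }\theta_k\text{ and }\theta_{k+1}\text{ for every }k\ge0 .
\end{equation}

Define numbers $d_k\in K$ and $K$-linear forms $x_k,y_k$ in $v=(p,q)\in K^2$ by $d_0=1$, $x_0=p+q$, $y_0=p-q$ and
\begin{equation}\label{eq:up}
d_k=\frac{s_k^2-1}{d_{k-1}},\qquad
x_k=\frac{s_kx_{k-1}-e_ky_{k-1}}{d_{k-1}},\qquad
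y_k=\frac{s_ky_{k-1}-e_kx_{k-1}}{d_{k-1}} .
\end{equation}
Solving for $x_{k-1}$ and $y_{k-1}$ gives
\begin{equation}\label{eq:down}
x_{k-1}=\frac{s_kx_k+e_ky_k}{d_k},\qquad y_{k-1}=\frac{s_ky_k+e_kx_k}{d_k}.
\end{equation}
We work with the module
\[
M=\{v\in K^2:x_0(v),y_0(v)\in\OO\},\qquad 2M\subset\OO^2\subset M .
\]

\begin{lemma}\label{lem:module}
For $k\ge1$ we have $d_k\in\OO$, and $(x_k,y_k)$ maps $M$ bijectively onto
\[
M_k=\{(x,y)\in\OO^2:s_kx+e_ky\equiv0\pmod{d_k}\}.
\]
The congruence is equivalent to $s_ky+e_kx\equiv0\pmod{d_k}$. The map $\gamma_k$ which fixes $x_k$ and multiplies $y_k$ by $s_k^2$ is an automorphism of $M$.
\end{lemma}

\begin{proof}
By induction, $d_{k-1}$ divides $s_{k-1}^2-1$ for $k\ge2$, and $s_{k-1}^2-1$ divides $s_k^2-1$. So $d_k\in\OO$, and $s_k^2\equiv1$ modulo both $d_{k-1}$ and $d_k$. Multiplying by $e_ks_k$ shows that the two congruences in the statement are equivalent.

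We claim that $(x_{k-1},y_{k-1})$ maps $M$ onto the set of $(x,y)\in\OO^2$ with
\[
s_kx-e_ky\equiv s_ky-e_kx\equiv0\pmod{d_{k-1}}.
\]
For $k=1$ this is the definition of $M$. For $k\ge2$ it is the induction hypothesis, because $e_k=-e_{k-1}$ and, as $m_{k-1}$ is odd, $s_k\equiv s_{k-1}\pmod{d_{k-1}}$. By \eqref{eq:up}, the claim says that $v\in M$ if and only if $x_{k-1},y_{k-1},x_k,y_k$ are all integral at $v$. By \eqref{eq:down}, this holds if and only if $(x_k(v),y_k(v))\in M_k$. The last assertion follows since $s_k^2$ is a unit congruent to $1$ modulo $d_k$.
\end{proof}

For $t>0$ let $Q_t(p,q)=t^{-1}p^2-tq^2$, and write $v'=(p',q')$. Define
\[
g_k(v)=Q_{\theta_k}(v)\,Q_{\theta_k}(v').
\]
Then $g_k(v)\to Q_\theta(v)Q_\theta(v')=\theta^{-2}\Phi(v)$ as $k\to\infty$.

\begin{lemma}\label{lem:formula}
For all $k\ge0$ and $v\in K^2$,
\begin{equation}\label{eq:Q}
Q_{\theta_k}(v)=\frac{x_ky_k}{d_k},\qquad
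Q_{\theta_k}(v')=(-1)^k\Bigl(\frac{x_ky_k}{d_k}\Bigr)',\qquad
g_k(v)=\frac{\Nm(x_k)\Nm(y_k)}{|\Nm(d_k)|},
\end{equation}
where $x_k=x_k(v)$ and $y_k=y_k(v)$. In particular $g_0(M)\subset\ZZ$, and $g_k\circ\gamma_k=g_k$ for $k\geq1$.
\end{lemma}

\begin{proof}
By \eqref{eq:up}, $x_k+y_k=2Ap$ and $x_k-y_k=2Bq$, where
\[
A=\prod_{j=1}^k\frac{s_j-e_j}{d_{j-1}},\qquad B=\prod_{j=1}^k\frac{s_j+e_j}{d_{j-1}}.
\]
Since $AB=d_k$ and $B/A=\theta_k$, we get $x_ky_k=A^2p^2-B^2q^2=d_kQ_{\theta_k}(v)$. Conjugation changes the sign of each factor of $\theta_k$, so $\theta_k'=(-1)^k\theta_k$, and the second formula follows. Finally $\Nm(d_kd_{k-1})=-(s_k-s_k^{-1})^2$ is negative, so $\Nm(d_k)$ has sign $(-1)^k$. This gives the third formula.
\end{proof}

The following proposition is the core of the proof of Theorem~\ref{thm:gap}.

\begin{proposition}\label{prop:gap}
For every $k\ge0$, the form $g_k$ takes no value in $[-\frac1{50},0)$ on $M$.
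\end{proposition}

\section{Proofs of Theorem~\ref{thm:gap} and Corollary~\ref{cor:sails} assuming Proposition~\ref{prop:gap}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
\textbf{Step 1: The gap.}
Letting $k\to\infty$ in Proposition~\ref{prop:gap} shows that $\Phi$ takes no value in $(-\theta^2/50,0)$ on $M\supset\OO^2$.

\smallskip
\textbf{Step 2: Small positive values.}
For $k\ge1$, Lemma~\ref{lem:module} gives $v\in M$ with $(x_k,y_k)=(1,-e_ks_k)$. Then $g_k(v)=|\Nm(d_k)|^{-1}$. From \eqref{eq:up} and \eqref{eq:Q},
\[
\frac{Q_{\theta_{k+1}}(v)}{Q_{\theta_k}(v)}=\kappa,\qquad\text{where}\quad
\kappa=\frac{(s_{k+1}-s_k)(s_{k+1}-s_k^{-1})}{s_{k+1}^2-1}\in(0,1).
\]
Since $\kappa'=-\kappa$, the second formula in \eqref{eq:Q} shows that the ratio at $v'$ is also $\kappa$. At any real point, $Q_t$ is a monotone function of $t$. By \eqref{eq:between}, the ratio $Q_\theta/Q_{\theta_k}$ therefore lies in $[\kappa,1]$ at both $v$ and $v'$, and
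\[
0<\Phi(v)\le\frac{\theta^2}{|\Nm(d_k)|}.
\]
The numbers $|\Nm(d_k)|$ are unbounded because $|\Nm(d_kd_{k-1})|\to\infty$. As $2v\in\OO^2$, the form $\Phi$ takes arbitrarily small values $\eta>0$ on $\OO^2$. It also takes the values $j^4\eta$ for $j\in\ZZ$, and on any fixed bounded interval these have gaps $O(\eta^{1/4})$. This proves (2).

\smallskip
\textbf{Step 3: There are no zeros.}
Suppose that $\Phi(v)=0$ for some non-zero $v=(p,q)\in\OO^2$. After replacing $v$ by $v'$ if necessary, $Q_\theta(v)=0$. The function $t\mapsto Q_t(v)$ is strictly decreasing. So by \eqref{eq:between} the numbers $Q_{\theta_k}(v)$ are non-zero, alternate in sign and tend to $0$.

If $Q_\theta(v')\ne0$, then $g_k(v)$ is negative and arbitrarily small for suitable $k$, contrary to Proposition~\ref{prop:gap}. If $Q_\theta(v')=0$, then $\theta^2=p^2/q^2$ equals its conjugate and is rational. In that case $\Phi$ is a rational form, contrary to Step~2. This completes the proof of (1), and shows that $\theta\notin K$.

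\smallskip
\textbf{Step 4: Different sequences.}
The function $\lambda(s)=\log\frac{s+1}{s-1}$ satisfies $\lambda(us)\le\lambda(s)/u$ for $u\ge1$. Hence
\[
\tfrac56\lambda(s_{k+1})<\lambda(s_{k+1})-\lambda(s_{k+2})<|\log(\theta/\theta_k)|<\lambda(s_{k+1}).
\]
Increasing $m_k$ by $2$ divides $\lambda(s_{k+1})$ by more than $6$. So $\theta$ and $s_1,\dots,s_k$ determine $m_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sails}]
The four factors of $\Phi$ map $\OO^2$ onto a lattice $\Lambda\subset\RR^4$, and they map the sixteen cones onto the orthants. The dual lattice consists of the points
\[
\tfrac12\bigl(a+b/\theta,\ a-b/\theta,\ a'+b'/\theta,\ a'-b'/\theta\bigr)
\]
with $a,b$ in the inverse different of $K$. Since $\theta\notin K$, neither lattice has a non-zero point on a coordinate hyperplane. This is total irrationality.

In each of the eight cones where $\Phi\le0$, the region $|\Phi|\ge\theta^2/50$ is closed and convex. It contains all non-zero integer points of the cone, and hence the sail. If some sail were periodic, that is, invariant under a group of rank three of positive diagonal matrices preserving $\Lambda$, then the diagonal orbit of $\Lambda$ would be compact. Mahler's criterion would then bound $|\Phi|$ from below, contrary to Theorem~\ref{thm:gap}(2).
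\end{proof}

\section{Proof of Proposition~\ref{prop:gap}}\label{sec:descent}

\subsection{Strategy}

Each $g_k$ corresponds to a closed non-compact torus orbit on the Hilbert modular space $\SL_2(\RR)^2/\SL_2(\OO)$, of the kind studied in \cite{To13}. Such an orbit is a cylinder, and a small value of $g_k$ corresponds to a square in the cylinder which is mapped into a cusp. These squares are analogous to the windows of a number wall \cite{ANL}, with a unit of $K$ in place of the variable $t$. In our case the $k$-th cylinder carries one large square, of positive sign. The narrow strip between its opposite sides follows the $(k-1)$-th cylinder, turned through a right angle. This picture only motivates the proof, which has two steps.

\medskip
\noindent\textbf{Step 1: Reduction} (Lemma~\ref{lem:reduce}).
If $g_k(v)$ is small and negative, then a power of $\gamma_k$ moves $v$ to a region where $g_{k-1}$ is comparable to $g_k$.

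\medskip
\noindent\textbf{Step 2: Descent} (Lemma~\ref{lem:descend}).
Iterating Step~1 could lose a constant factor each time. We prevent this by modifying $|g_k|$ to a quantity which grows by a factor of at most $\rho_k^{-2}$ when $k$ is lowered.

\subsection{Reduction}

For $v\in M$ with $g_k(v)\ne0$, put $r=y_k(v)/x_k(v)$, and let $Z_k(v)$ be the multiset
\[
Z_k(v)=\{r,\ 1/r,\ r',\ 1/r'\}.
\]

\begin{definition}
Let $k\ge1$. A vector $v\in M$ is \emph{$k$-reduced} if $g_k(v)<0$ and $|z|\le s_k/10$ for all $z\in Z_k(v)$. For such $v$ we set
\[
I_k(v)=|g_k(v)|\prod_{z\in Z_k(v)}\min\Bigl(1,\,1+\frac{e_kz}{s_k}\Bigr).
\]
\end{definition}

\begin{lemma}\label{lem:reduce}
Let $k\ge1$ and $v\in M$ satisfy $-\frac1{22}\le g_k(v)<0$. Then $\gamma_k^jv$ is $k$-reduced for some $j\in\ZZ$.
\end{lemma}

\begin{proof}
We omit the index $k$. The map $\gamma$ preserves $g$ and multiplies $|r/r'|$ by $s^4$. So we may assume that
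\begin{equation}\label{eq:domain}
s^{-2}\le|r/r'|\le s^2 .
\end{equation}
If $sx+ey=0$, then $\Nm(y)=\Nm(x)$ and $g(v)\geq0$. This is excluded by the sign of $g(v)$. So $sx+ey$ is a non-zero multiple of $d$. Since $\Nm(x)$ and $\Nm(y)$ are non-zero integers,
\[
|\Nm(sx+ey)|\ge|\Nm(d)|\ge22\,|\Nm(x)\Nm(y)|\ge22\max\bigl(|\Nm(x)|,|\Nm(y)|\bigr).
\]
Put $a=|r|/s$ and $b=s|r'|$, and divide by $|\Nm(sx)|=|\Nm(x)|$. This gives
\[
(1+a)(1+b)\ge22\max(1,ab).
\]
By \eqref{eq:domain} we have $a\le b$, and therefore $2b\ge a+b\ge20\max(1,ab)$. Thus $b\ge10$ and $a\le\frac1{10}$, which means that $|1/r'|\le s/10$ and $|r|\le s/10$.

Both $M_k$ and \eqref{eq:domain} are symmetric in $x$ and $y$. Interchanging them gives the same bound for $|r'|$ and $|1/r|$.
\end{proof}

\subsection{Descent}

\begin{lemma}\label{lem:descend}
Let $k\ge1$ and let $v$ be $k$-reduced.
\begin{enumerate}
\item We have $g_{k-1}(v)<0$ and $|g_{k-1}(v)|\le\frac32\rho_k^{-2}I_k(v)$.
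\item If $k\ge2$ and $\tilde v=\gamma_{k-1}^jv$ is $(k-1)$-reduced, then $I_{k-1}(\tilde v)\le\rho_k^{-2}I_k(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s,e,\rho$ for $s_k,e_k,\rho_k$. For $z\in Z_k(v)$ put $\eps_z=ez/s$, so that $|\eps_z|\le\frac1{10}$. By \eqref{eq:down} and \eqref{eq:Q},
\begin{equation}\label{eq:ratio}
\frac{g_{k-1}(v)}{g_k(v)}=\frac{\Nm\bigl((s+er)(s+e/r)\bigr)}{(s-s^{-1})^2}
=\rho^{-2}\prod_{z\in Z_k(v)}(1+\eps_z).
\end{equation}
The second equality uses $(s^{-1}+er')(s^{-1}+e/r')=(1+er'/s)(1+e/(r's))$. The ratio is positive, and
\[
|g_{k-1}(v)|=\rho^{-2}I_k(v)\prod_z\max(1,1+\eps_z)\le(1.1)^4\rho^{-2}I_k(v).
\]
This proves (1).

For (2), let $\mu(z)=(sz+e)/(s+ez)$. By \eqref{eq:down}, $y_{k-1}(v)/x_{k-1}(v)=\mu(r)$. We have $\mu(1/z)=1/\mu(z)$ and $\mu(r)'=\mu(1/r')$, so $Z_{k-1}(v)=\mu(Z_k(v))$. Put
\[
\eps_z^*=\frac{e_{k-1}\,\mu(z)}{s}=-\frac{e\,\mu(z)}{s}.
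\]
A direct computation gives
\begin{equation}\label{eq:inverse}
(1+\eps_z)(1+\eps_z^*)=\rho .
\end{equation}
In particular $|\eps_z^*|<1$.

Passing from $v$ to $\tilde v$ replaces each $\mu(z)\in Z_{k-1}(v)$ by an element $\tilde z=\mu(z)s_{k-1}^{\pm2j}$ of $Z_{k-1}(\tilde v)$. Put $\tilde\eps_z=e_{k-1}\tilde z/s_{k-1}$. Since $s$ is an odd power of $s_{k-1}$,
\[
\eps_z^*=\tilde\eps_z\,s_{k-1}^{2n}\qquad\text{for some }n=n(z)\in\ZZ .
\]
As $\tilde v$ is $(k-1)$-reduced and $1/\tilde z\in Z_{k-1}(\tilde v)$, we have $|\tilde z|\ge10/s_{k-1}$. Equivalently, $|\tilde\eps_z|s_{k-1}^2\ge10$. Together with $|\eps_z^*|<1$, this forces $n\le0$. Thus $\eps_z^*$ lies between $0$ and $\tilde\eps_z$, and
\[
0<\min(1,1+\tilde\eps_z)\le\min(1,1+\eps_z^*).
\]
Using $g_{k-1}(\tilde v)=g_{k-1}(v)$ and then \eqref{eq:ratio} and \eqref{eq:inverse}, we conclude that
\begin{align*}
I_{k-1}(\tilde v)&\le|g_{k-1}(v)|\prod_z\min(1,1+\eps_z^*)\\
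&=\rho^{-2}|g_k(v)|\prod_z\min(1+\eps_z,\rho)\le\rho^{-2}I_k(v).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Suppose that $-\frac1{50}\le g_l(v)<0$ for some $v\in M$. Then $l\ge1$, since $g_0$ is integral on $M$. We construct, for $k=l,l-1,\dots,1$, a $k$-reduced vector $v_k$ with
\[
I_k(v_k)\le\frac1{50}\prod_{j=k+1}^l\rho_j^{-2}.
\]
Lemma~\ref{lem:reduce} provides $v_l$. Given $v_k$, Lemma~\ref{lem:descend}(1) and \eqref{eq:rho} show that
\begin{equation}\label{eq:small}
0<-g_{k-1}(v_k)\le\frac32\cdot\frac32\cdot\frac1{50}<\frac1{22}.
\end{equation}
If $k\ge2$, Lemma~\ref{lem:reduce} now provides $v_{k-1}=\gamma_{k-1}^jv_k$, and Lemma~\ref{lem:descend}(2) gives the required bound. For $k=1$, the inequality \eqref{eq:small} contradicts $g_0(v_1)\in\ZZ$.
\end{proof}

\section{Proof of Theorem~\ref{thm:littlewood}}\label{sec:littlewood}

We approach $\alpha$ and $\beta$ from above by fractions, changing one of them at a time. Each change appends to a continued fraction a mirror image of a word followed by the word itself, in the spirit of the folding constructions of \cite{PS}.

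\subsection{Auxiliary results}

A \emph{chain} from $v_0$ to $v_n$ is a sequence $v_0,\dots,v_n\in\ZZ^2$, with $n\ge1$, such that
\[
\det(v_0,v_1)=1,\qquad v_{j-1}+v_{j+1}=t_jv_j,\quad t_j\in\{3,4\}\qquad(0<j<n).
\]
Its \emph{word} is $(t_1,\dots,t_{n-1})$. A fraction $c/h$, with $h\ge1$, is \emph{admissible} if there is a chain from $(1,0)$ to $(c,h)$. Then $\gcd(c,h)=1$. Applying a shear shows that admissibility depends only on $c$ modulo $h$.

\begin{lemma}\label{lem:chains}
Let $c/h$ be admissible, with word $W$.
\begin{enumerate}
\item A chain from $v$ to $w$ with word $W$ has $\det(v,w)=h$ and $w\equiv cv\pmod h$. A chain from $v$ to $w$ with the reversed word has $\det(v,w)=h$ and $cw\equiv v\pmod h$.
\item If $y\equiv cz\pmod h$ and $0<z<h$, then $h/z\le6|y|$.
\item In any chain with $v_0=(1,0)$, the second coordinates $y_j$ of the vectors $v_j$ satisfy $y_j\ge(\det(v_i,v_j)+1)\,y_i>0$ for $1\le i<j$.
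\end{enumerate}
\end{lemma}

\begin{proof}
(1) Two chains with the same word differ by an element of $\SL_2(\ZZ)$, and the first assertion is clear for the chain from $(1,0)$ to $(c,h)$. For the second, reverse the chain and apply an integer matrix of determinant $-1$.

(2) Here $h>1$, and modulo $1$ the number $-c/h$ is the reciprocal of the minus continued fraction $t_1-1/(t_2-\cdots-1/t_{n-1})$. The latter equals $t_1$ if $n=2$, and
\[
[t_1-1;1,t_2-2,1,\dots,t_{n-2}-2,1,t_{n-1}-1]
\]
otherwise. So $-c/h$ has partial quotients at most $4$. Let $q_i\le z<q_{i+1}$ be denominators of consecutive convergents. Then $|y|/h\ge\|cz/h\|\ge1/(q_i+q_{i+1})\ge1/(6z)$.

(3) We have $y_0=0$, $y_1=1$ and $y_{i+1}\ge2y_i$. Write $v_j=h_j(v_{i+1}-v_i)+k_jv_i$, where $h_j=\det(v_i,v_j)$. Both coefficients satisfy the recurrence of the chain. They start from $(h_i,h_{i+1})=(0,1)$ and $(k_i,k_{i+1})=(1,1)$, so both are at least $1$ for $j>i$. The claim follows.
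\end{proof}

Call a pair of fractions $(a/b,\,a^*/h)$ \emph{compatible} if $ha/b$ and $ba^*/h$ are admissible. The notion is symmetric, and it implies $\gcd(b,ha)=\gcd(h,ba^*)=1$.

\begin{lemma}\label{lem:move}
Let $(a_0/b_0,\,a^*/h)$ be compatible. There are fractions $a_1/b_1$ and $a_2/b_2$ such that $(a_2/b_2,\,a^*/h)$ is compatible and
\begin{gather}
a_jb_{j+1}-a_{j+1}b_j=1,\qquad b_{j+1}\ge(h+1)b_j\qquad(j=0,1),\label{eq:farey}\\
a^*b_1\equiv1,\qquad b_2\equiv b_0\pmod h.\label{eq:cong}
\end{gather}
There are at least two possible values of $b_1$.
\end{lemma}

\begin{proof}
Put $c=b_0a^*$ and let $W$ be the word of $c/h$. Take the chain from $(1,0)$ to $w_0=(ha_0,b_0)$. Prolong its word by a letter $t\in\{3,4\}$ and the reverse of $W$, and let $w_1$ be the new endpoint. Prolong it further by the letter $3$ and $W$, and let $w_2$ be the new endpoint. By Lemma~\ref{lem:chains}(1),
\[
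\det(w_0,w_1)=\det(w_1,w_2)=h,\qquad w_0\equiv cw_1\equiv w_2\pmod h .
\]
Since $c$ is invertible modulo $h$, we can write $w_j=(ha_j,b_j)$ with integers $a_j,b_j$. The displayed relations and Lemma~\ref{lem:chains}(3) give \eqref{eq:farey} and \eqref{eq:cong}. The fraction $ha_2/b_2$ is admissible by construction, and $b_2a^*/h$ is admissible since $b_2a^*\equiv c\pmod h$. Changing $t$ from $3$ to $4$ adds $hw_0$ to $w_1$.
\end{proof}

\subsection{The construction}

Start from the compatible pair $(1/1,1/1)$ and apply Lemma~\ref{lem:move} alternately to the first and to the second fraction. We call each application a \emph{move}. Keeping also the intermediate fractions, we obtain two decreasing sequences. In each of them, consecutive terms are Farey neighbours and the denominators at least double. Let $\alpha$ and $\beta$ be the limits.

In either sequence, three consecutive terms satisfy
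\begin{equation}\label{eq:three}
(a_{j-1},b_{j-1})+(a_{j+1},b_{j+1})=u_j\,(a_j,b_j)\qquad\text{with an integer }u_j\ge3 .
\end{equation}
So the terms are the convergents of the minus continued fraction of the limit. In particular, different choices in Lemma~\ref{lem:move} give different pairs $(\alpha,\beta)$, and we obtain continuum many pairs.

\begin{proof}[Proof of Theorem~\ref{thm:littlewood}]
\textbf{Step 1: The lower bound.}
Fix $q\ge1$, and put $p=\lfloor q\alpha\rfloor$ and $p^*=\lfloor q\beta\rfloor$. Define the \emph{weight} of a term $a/b$ to be $qa-pb$ in the first sequence and $qa-p^*b$ in the second. All weights are positive integers, because the terms exceed their limits.

By \eqref{eq:three}, the weights $\ell_j$ of either sequence satisfy $\ell_{j-1}+\ell_{j+1}\ge3\ell_j$. Moving away from a smallest weight in either direction, they at least double at every step after the first. Therefore
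\begin{equation}\label{eq:sum}
\sum_j\frac1{\ell_j}\le5\qquad\text{for each of the two sequences.}
\end{equation}

We follow the quantity
\[
R(\xi,\eta)=\frac1{q\,(q\xi-p)(q\eta-p^*)}
\]
along the compatible pairs $(\xi,\eta)$. Initially $R(1,1)\le1$. Consider a move of the first fraction, in the notation of Lemma~\ref{lem:move}; moves of the second fraction are symmetric. Let $\ell_0,\ell_1,\ell_2$ be the weights of $a_0/b_0$, $a_1/b_1$, $a_2/b_2$, and let $\lambda$ be the weight of $a^*/h$. By \eqref{eq:farey},
\begin{equation}\label{eq:q}
q=b_1\ell_0-b_0\ell_1=b_2\ell_1-b_1\ell_2 .
\end{equation}
So the move increases $R$ by
\begin{equation}\label{eq:increment}
\frac{h}{q\lambda}\Bigl(\frac{b_2}{\ell_2}-\frac{b_0}{\ell_0}\Bigr)
=\frac{h}{\lambda\ell_0\ell_1}+\frac{h}{\lambda\ell_1\ell_2}.
\end{equation}
(This is an instance of the familiar additivity of the Laplace transform of a cone under subdivision; see \cite{Br}.)

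Since $\lambda\equiv a^*q\pmod h$, the relations \eqref{eq:cong} and \eqref{eq:q} give, with $c=b_0a^*$,
\[
\ell_0-\lambda\equiv c\ell_1\equiv\ell_2+\lambda\pmod h .
\]
It follows that $h/\ell_1\le6(\ell_i+\lambda)$ for $i=0,2$. Indeed, this is trivial if $\ell_1\ge h$, and it follows from Lemma~\ref{lem:chains}(2) otherwise. Hence \eqref{eq:increment} is at most
\[
6\Bigl(\frac1{\ell_0}+\frac1{\ell_2}+\frac2\lambda\Bigr).
\]
Each term of either sequence occurs at most once in each of the roles $\ell_0$, $\ell_2$ and $\lambda$. By \eqref{eq:sum}, $R$ never exceeds $1+24\cdot10=241$. Passing to the limit in $1/R\ge1/241$ gives $q\{q\alpha\}\{q\beta\}\ge1/241$.

\smallskip
\textbf{Step 2: Linear independence.}
Let $(a/b,\,a^*/h)$ be one of the compatible pairs. By \eqref{eq:farey}, the denominator following $b$ is at least $hb$, and the one following $h$ is at least $bh$. Thus
\[
0<\frac ab-\alpha\le\frac2{hb^2},\qquad 0<\frac{a^*}h-\beta\le\frac2{bh^2}.
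\]
Suppose that $k_0+k_1\alpha+k_2\beta=0$ with integers $k_i$. Then the integer $k_0bh+k_1ah+k_2a^*b$ has absolute value at most $2|k_1|/b+2|k_2|/h$, so it vanishes once $b$ and $h$ are large. Then $b\mid k_1$ and $h\mid k_2$. As $b,h\to\infty$, all the $k_i$ are zero.

\smallskip
\textbf{Step 3: The explicit pair.}
Choose $t=3$ in every move. Then all letters equal $3$, and the second coordinates in a chain from $(1,0)$ are $F_0,F_2,F_4,\dots$. If $b_0=F_n$ and $h=F_m$ with $n,m$ even, the move gives $b_1=F_{n+m}$ and $b_2=F_{n+2m}$. It lowers the fraction by
\[
\frac{b_0+b_2}{b_0b_1b_2}=\frac{L_m}{F_nF_{n+2m}}.
\]
In the $k$-th move we have $(n,m)=(n_{k-1},n_k)$, and \eqref{eq:pair} follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:faces}}\label{sec:faces}

\subsection{Notation and setup}

For a non-singular $3\times3$ matrix $X$, let $C(X)$ be the cone spanned by its rows. The dual cone $C(X)^*=\{\xi:X\xi\ge0\}$ is spanned by the columns of $X^{-1}$. A simplicial cone $C$ is totally irrational exactly when no edge of $C$ or of $C^*$ is orthogonal to a non-zero integer vector. Let $J$ be the matrix with all entries $1$, let $\one=(1,1,1)$, and let $\mathbf e_i$ be the standard basis vectors.

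The next lemma adds a ring of three faces around a given cone.

\begin{lemma}\label{lem:ring}
Let $X,Y$ be integer matrices with $YX^{\mathsf T}=J+A$, where $A=\diag(a_1,a_2,a_3)$ and $a_i>0$. Let $B=A+|\det Y|\,T$, where $T$ is diagonal with positive integer diagonal entries, and define $Z$ by $YZ^{\mathsf T}=J+B$. Denote the rows of $X,Y,Z$ by $x_i,y_i,z_i$.

Then $Z$ is an integer matrix with $ZY^{\mathsf T}=J+B$, the $x_i$ lie in the interior of $C(Z)$, and $C(Z)\subset C(Y)^*$. Moreover, $C(Z)$ is the union of $C(X)$ and the cones over the three convex quadrilaterals
\[
x_jx_lz_lz_j\subset\{\xi:\langle y_i,\xi\rangle=1\},\qquad\{i,j,l\}=\{1,2,3\}.
\]
\end{lemma}

\begin{proof}
The matrices $J+A$ and $J+B$ are symmetric and positive definite, so $X,Y,Z$ are non-singular. The matrix $Z^{\mathsf T}=X^{\mathsf T}+|\det Y|\,Y^{-1}T$ is integral.

Write $B=\diag(b_1,b_2,b_3)$. In the coordinates $Y\xi$, the cone $C(Y)^*$ is the positive octant, and
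\[
x_i=\one+a_i\mathbf e_i,\qquad z_i=\one+b_i\mathbf e_i,\qquad 0<a_i<b_i .
\]
The sums $\sum x_i/a_i$ and $\sum z_i/b_i$ are positive multiples of $\one$. So $\one$ is interior to both cones, and $x_i$, which lies between $\one$ and $z_i$, is interior to $C(Z)$. The cones $C(X)$ and $C(Z)$ are the unions of the cones over the triangles $\one x_jx_l$ and $\one z_jz_l$ respectively. The second triangle is the union of the first and the stated quadrilateral.
\end{proof}

\subsection{Choice of the cone}

Start with
\[
X_0=\begin{pmatrix}5&1&2\\2&5&1\\1&2&5\end{pmatrix},\qquad
X_1=\begin{pmatrix}3&-1&0\\0&3&-1\\-1&0&3\end{pmatrix},\qquad
X_1X_0^{\mathsf T}=J+13I .
\]
For $k\ge1$, let $X_{k+1}$ be the matrix $Z$ given by Lemma~\ref{lem:ring} for $(X,Y)=(X_{k-1},X_k)$, and write $X_kX_{k+1}^{\mathsf T}=J+A_k$. The diagonal entries $a_1,a_2,a_3$ of $A_k$ can be chosen freely in three infinite arithmetic progressions. We choose them so that the following conditions hold.
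\begin{itemize}
\item[(a)] No column of $X_{k+1}^{-1}$ is orthogonal to an integer vector $m$ with $0<|m|\le k$.
\item[(b)] If $D$ is a simplicial cone with $C(X_{k+1})\subset D\subset C(X_k)^*$, then the edges of $D$ lie within angle $1/k$ of the corresponding edges of $C(X_k)^*$, and none of them is orthogonal to an integer vector $m$ with $0<|m|\le k-1$.
\end{itemize}
As the $a_i$ tend to infinity, the edges of $C(X_{k+1})$ tend to those of $C(X_k)^*$, and hence so do the edges of $D$. By (a) at the previous step, (b) holds as soon as all the $a_i$ are large.

For (a), we have $X_{k+1}^{-1}=X_k^{\mathsf T}(J+A_k)^{-1}$. The first column of $(J+A_k)^{-1}$ is proportional to $(a_2a_3+a_2+a_3,\,-a_3,\,-a_2)$, whose entries are linearly independent polynomials. The same holds for the other columns. So (a) only asks that $(a_1,a_2,a_3)$ avoid the zeros of one non-zero polynomial. Infinitely many choices therefore remain at every step.

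The cones $C(X_{2k})$ increase, the cones $C(X_{2k+1})^*$ decrease, and each of the former lies in each of the latter. By (b), the two sequences converge to the same simplicial cone $C$. Condition (b) applies to $D=C$ for odd $k$ and to $D=C^*$ for even $k$. Hence $C$ is totally irrational.

\subsection{The faces}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
Let $o=(1,1,1)$ and, with indices modulo $3$,
\begin{gather*}
p_1=(1,2,1),\quad p_2=(1,1,2),\quad p_3=(2,1,1),\\
r_1=(1,2,5),\quad r_2=(5,1,2),\quad r_3=(2,5,1).
\end{gather*}
The $r_i$ are the rows of $X_0$. The convex quadrilateral $o\,p_ir_ip_{i+1}$ lies in the plane $\xi_i=1$. The triangle $p_ir_ir_{i-1}$ lies in the plane $3\xi_i-\xi_{i+1}=1$, which is given by the $i$-th row of $X_1$.

In the coordinates $X_1\xi$, the point $o$ becomes $(2,2,2)$. The point $p_1$ becomes $(1,5,2)$, which is interior to the triangle with vertices $\one$, $r_3=(1,14,1)$ and $r_1=(1,1,14)$. By cyclic symmetry, all six polygons lie in $C(X_0)$. They form a disc bounded by the sides of the triangle $r_1r_2r_3$, so the cones over them cover $C(X_0)$. The same coordinates show that each triangle $p_ir_ir_{i-1}$, together with the adjacent quadrilateral between $C(X_0)$ and $C(X_2)$, forms a convex pentagon.

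Let $\mathcal P$ consist of the three quadrilaterals at $o$, these three pentagons, and the quadrilaterals between $C(X_{2k})$ and $C(X_{2k+2})$ for all $k\ge1$. By Lemma~\ref{lem:ring}, the cones over the polygons of $\mathcal P$ cover the interior of $C$. Every bounded set meets only finitely many of the polygons.

Each $\Pi\in\mathcal P$ has integer vertices in $C$ and lies in a plane $\langle w,\xi\rangle=1$, where $w$ is some $\mathbf e_i$ or a row of some $X_{2k+1}$. The vectors $\mathbf e_i$ are interior to $C(X_1)$, since
\[
26\,\mathbf e_1=9(3,-1,0)+3(0,3,-1)+(-1,0,3).
\]
The rows of $X_{2k+1}$ are interior to $C(X_{2k+3})\subset C^*$. So the vectors $w$ are pairwise distinct integer vectors in the interior of $C^*$. In particular, $\langle w,\xi\rangle\ge1$ for every non-zero integer point $\xi\in C$. Thus $\Pi$ lies in a face of level one.

Every ray in the interior of $C$ therefore enters the Klein polyhedron at a point of one of the polygons, and stays in its interior afterwards. So the sail is the union of the polygons. Since they lie in distinct planes, they are exactly its faces. Finally, different choices of the matrices $A_k$ give different sails, so we obtain continuum many cones.
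\end{proof}

\end{document}
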